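\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\FF{\mathbb{F}}
\def\Af{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\Sn{\mathfrak{S}_n}
\def\mm{\mathfrak{m}}
\def\OO{\mathcal{O}}
\def\Xb{\overline{X}}
\DeclareMathOperator{\tr}{tr}

\title[Primes in short intervals and progressions]{Primes in short intervals and arithmetic progressions over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a finite field $\FF_q$ of characteristic $p$, we count the irreducible polynomials of degree $n$ with prescribed leading coefficients and a prescribed residue modulo an arbitrary polynomial. It is proved that the expected asymptotic formula holds, for $q$ fixed and $n\to\infty$, in all intervals of length $q^{\varepsilon n}$ once $q$ is large in terms of $\varepsilon$, and for all moduli of degree at most $(1-\varepsilon)n$ once $p$ is large in terms of $\varepsilon$. The error term approaches square-root cancellation as $p$ grows. The proof rests on Betti number bounds and vanishing cycles.
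\end{abstract}

\maketitle

\section{Introduction}

The distribution of primes in short intervals and in arithmetic progressions is a central question of number theory. Over $\FF_q[T]$ both problems are cases of a single one. Fix a monic polynomial $M$ of degree $d$ and an integer $m\geq0$, and assume that $h:=n-m-d\geq 1$. A \emph{class} is a set
$$\{f\in\FF_q[T]\ :\ f\equiv f_0 \bmod M,\ \ \deg(f-f_0)<n-m\},$$
where $f_0$ is monic of degree $n$ and prime to $M$. There are $q^m\varphi(M)$ classes, each with $q^h$ elements. One expects the irreducible polynomials to be equidistributed among them as soon as $h\geq\varepsilon n$, whereas the Riemann hypothesis gives this only when $h$ is somewhat larger than $n/2$ \cite{Hay,Rhin}. In this paper we study the range $h<n/2$, with $q$ fixed and $n\to\infty$.

\medskip

The other limit, with $n$ fixed and $q\to\infty$, was treated by Bank, Bary-Soroker and Rosenzweig \cite{BBR}. For short intervals, Sawin \cite{Saw21} obtained nearly square-root cancellation in $q$, but with a factor $(n+2)^{2n-h}$ that makes the estimate for primes trivial when $q$ is fixed. He later reached every level of distribution below $1$, for $q$ fixed and large, when $m=0$ and $M$ is squarefree \cite{Saw24}. Both papers raise the problem of general moduli, and name the lack of a suitable compactification as the obstacle. When $p$ is odd and $q$ is large in terms of $p$, general moduli were handled for the M\"obius function by Sawin and Shusterman \cite{SS}, and for primes, up to a level slightly above $1/2$, by Bagshaw \cite{Bag}. Very recently, in their work on Landau's problems, Gou, Wang and Xu \cite{GWX} proved Betti number bounds suited to a fixed $q$ by means of a low-degree parameterization of squarefree polynomials. Legendre's problem is one of Landau's, and we claim no priority for that application of our results.

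\medskip

Our main result (Theorem \ref{thm:main}) is an explicit estimate for every factorization function on every class, with no condition on the modulus. For the von Mangoldt function it implies that the sum over any class differs from the average over all classes by at most
$$6^n\,q^{\frac12\left(h+\frac np+1\right)}.$$
It follows (Corollary \ref{cor:primes}) that, for $q$ large, the primes have any prescribed level of distribution below $p/(p+1)$ to \emph{all} moduli. This level is $2/3$ in characteristic $2$, and it tends to $1$ with $p$, in particular over prime fields. As far as we know, no level close to $1$ was previously available for general moduli. In every characteristic we also reach level $1-\varepsilon$ for short intervals, and for moduli in which no exponent is divisible by $p$. The case that remains open is described in Remark \ref{rem:open}.

\medskip

A second result (Theorem \ref{thm:betti}) bounds by $3^n\dim\rho$ the sum of the Betti numbers of the sheaf attached to a representation $\rho$ of $\Sn$, on any affine subspace of the space of polynomials. Both theorems use an elementary rank computation (Lemma \ref{lem:dd}), in the spirit of an idea of Bus\'e and Karasoulou \cite{BK}: where the variables take $\nu$ distinct values, an $\Sn$-equivariant system reduces to $\nu$ divided differences of increasing order. The lemma replaces Bertini's theorem in characteristic $p$, and it locates the points of our compactification at which a change of class cannot be undone by moving the roots. The comparison of special and general sections follows Deligne, Katz, and Wan and Zhang \cite{Kat93,Kat03,WZ}. From Sawin we take the sheaves themselves, the use of logarithmic derivatives \cite{Saw21}, and the plan of comparing classes through a compactification that is locally a product \cite{Saw24}.

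\medskip

Section \ref{sec:prelim} collects the material we need. The Betti number bound is proved in Section \ref{sec:betti} and the main estimate in Section \ref{sec:main}. Section \ref{sec:primes} applies it to primes.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k=\overline{\FF}_q$ and $\ell\neq p$ is a prime. We fix an isomorphism $\Ql\simeq\mathbb{C}$. Cohomology is taken over $k$, and Tate twists are omitted when only dimensions matter.

\subsection{Divided differences}

For $z\in\Af^n$ put $f_z=\prod_i(t-z_i)$. Let $\pi:\Af^n\to\Af^n$ be the map $z\mapsto f_z$ onto the space of monic polynomials of degree $n$. It extends to a finite map $\pi:(\PP^1)^n\to\PP^n$, whose target is the space of nonzero sections of $\OO(n)$ up to scalars.

If $\xi$ is a linear form on polynomials, the critical points of $\xi(f_z)$ are the zeros of the $\Sn$-equivariant system $P^{\{i\}}=\xi(f_z/(t-z_i))$. Its divided differences in the sense of \cite{BK} are $P^I=\xi(f_z/\prod_{i\in I}(t-z_i))$. Part (a) of the following lemma parallels the splitting of this system.

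\begin{lem}\label{lem:dd}
\begin{enumerate}
\item[(a)] At a point of $(\PP^1)^n$ with exactly $\nu$ distinct coordinates, the differential of $\pi$ has rank $\nu$.
\item[(b)] Let $y_1,\dots,y_\nu\in k$ be distinct, and let $E\in k[t]$ vanish at none of them. Then $1,\frac1{t-y_1},\dots,\frac1{t-y_\nu}$ span a subspace of $k[t]/(E)$ of dimension $\min(\nu+1,\deg E)$.
\end{enumerate}
\end{lem}

\begin{proof}
The divided difference of $y\mapsto1/(t-y)$ at $y_1,\dots,y_j$ is $1/\prod_{i\leq j}(t-y_i)$. Passing to divided differences is an invertible triangular operation, so the fractions $1/(t-y_j)$ span the space of all $g/\prod_j(t-y_j)$ with $\deg g<\nu$. For (a), we may assume that $z\in\Af^n$ after a change of coordinate on $\PP^1$; the image of the differential is then $f_z$ times this space. For (b), adjoining $1$ gives all numerators of degree at most $\nu$, and the denominator is invertible modulo $E$.
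\end{proof}

\subsection{Factorization functions}\label{sub:fact}

Following \cite[\S3]{Saw21}, attach to a representation $\rho$ of $\Sn$ the sheaf $K_\rho=(\pi_*\Ql\otimes\rho)^{\Sn}$ on $\Af^n$. It is pointwise pure of weight $0$, and we write $F_\rho$ for its trace function. On monic polynomials of degree $n$, the M\"obius and von Mangoldt functions are
\begin{equation}\label{eq:hooks}
\mu=(-1)^nF_{\mathrm{sgn}},\qquad \Lambda=\sum_{i=0}^{n-1}(-1)^iF_{\wedge^i\mathrm{std}},
\end{equation}
where $\mathrm{std}$ is the standard representation, of dimension $n-1$.

For a composition $\alpha$ of $n$, let $\rho_\alpha$ be the permutation representation on the cosets of the Young subgroup $\mathfrak{S}_\alpha$. Then $K_{\rho_\alpha}$ is the direct image of $\Ql$ under the multiplication map $\prod_i\Af^{\alpha_i}\to\Af^n$, and $F_{\rho_\alpha}(f)$ counts the factorizations of $f$ into monic factors of degrees $\alpha_1,\alpha_2,\dots$ The $\rho_\alpha$ span the Grothendieck group of representations of $\Sn$.

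\subsection{Cohomological tools}\label{sub:tools}

We rely on the following standard results.

\medskip

\noindent\emph{Artin's theorem.} If $g$ is affine, then $Rg_!$ preserves ${}^pD^{\geq0}$. If $g$ is also quasi-finite, then $Rg_!$ preserves perversity \cite[\S4.1]{BBD}.

\medskip

\noindent\emph{Complete intersections.} On a local complete intersection of pure dimension $h$, the complex $\Ql[h]$ is perverse \cite[III.6.5]{KW}. This applies to $\pi^{-1}(L)$ for every affine subspace $L$ of dimension $h$. Hence $K_\rho|_L[h]$ is perverse, and $H^i_c(L,K_\rho)=0$ unless $h\leq i\leq2h$.

\medskip

\noindent\emph{Fourier transform.} The $\ell$-adic Fourier transform preserves perversity \cite[III.8]{KW}.

\medskip

\noindent\emph{Vanishing cycles.} Let $Y$ be proper over a strictly henselian trait, with fibers of dimension at most $h$, and let $\mathcal F$ be a constructible sheaf on $Y$. The cone of the specialization map from the cohomology of the special fiber $Y_0$ to that of the geometric generic fiber is $R\Gamma(Y_0,R\Phi\mathcal F)$ \cite[XIII]{SGA7}. The support of $R^b\Phi\mathcal F$ has dimension at most $h-b$ \cite[4.4.2]{BBD}. The complex $R\Phi\Ql$ vanishes wherever $Y$ is \'etale locally the product of the trait with a $k$-scheme \cite[Th.~finitude, 2.16]{SGA45}.

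\medskip

\noindent\emph{Weights.} If $\mathcal F$ is mixed of weights $\leq w$, then $R^ig_!\mathcal F$ is mixed of weights $\leq w+i$. An irreducible lisse mixed sheaf is pure \cite[3.3.1, 3.4.1]{Del}.

\section{Betti numbers of a linear section}\label{sec:betti}

\begin{thm}\label{thm:betti}
Let $L\subset\Af^n_k$ be any affine subspace of dimension $h$, and let $\rho$ be any representation of $\Sn$. For $0\leq r\leq h$,
$$\dim H_c^{2h-r}(L,K_\rho)\leq2^r\binom nr\dim\rho .$$
In particular, the sum of the Betti numbers is at most $B(n,h)\dim\rho$, where
$$B(n,h):=\sum_{r=0}^h2^r\binom nr\leq3^n.$$
\end{thm}

We first decompose the Euler characteristic of a general section over the partitions of $n$. We then compare an arbitrary section with general ones.

\subsection{The decomposition formula}

For a partition $\lambda\vdash n$, let $\rho(\lambda)$ be the character of $\rho$ at a permutation of cycle type $\lambda$, and let $z_\lambda$ be the order of the centralizer of that permutation. Let $e_j(\lambda)$ be the $j$th elementary symmetric function of the parts of $\lambda$.

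\begin{prop}\label{prop:euler}
Let $L$ be a general affine subspace of dimension $r$ and codimension $c=n-r\geq1$. Then
\begin{equation}\label{eq:euler}
\chi_c(L,K_\rho)=\sum_{\lambda\vdash n}\frac{\rho(\lambda)}{z_\lambda}\sum_{j=c}^n(-1)^{j-c}\binom{j-1}{c-1}\,j!\,e_j(\lambda).
\end{equation}
Moreover $|\chi_c(L,K_\rho)|\leq2^r\binom nr\dim\rho$.
\end{prop}

\begin{exmp}
For $\rho=\mathrm{sgn}$ and $r=1$, the formula gives $3-2n$. When $p$ is odd, this agrees with the fact that $K_{\mathrm{sgn}}$ is the quadratic character sheaf of the discriminant, which has $2n-2$ zeros on a general line.
\end{exmp}

\begin{proof}[Proof of Proposition \ref{prop:euler}]
Both sides of \eqref{eq:euler} are additive in $\rho$, so we may take $\rho=\rho_\alpha$. Let $\pi_\alpha:Y=\prod_i\PP^{\alpha_i}\to\PP^n$ be the multiplication map.

We claim that a general linear subspace of $\PP^n$ is transversal to $\pi_\alpha$. The points $y\in Y$ for which $\pi_\alpha(y)$ has exactly $\nu$ distinct roots form a set of dimension at most $\nu$. At such a point $d\pi_\alpha$ has rank at least $\nu$, by Lemma \ref{lem:dd}(a), since $\pi$ factors through a surjection onto $Y$. Consider the pairs $(y,\Pi)$, where $\Pi$ is a hyperplane through $\pi_\alpha(y)$ that contains the image of $d\pi_\alpha$. They form a set of dimension at most $\max_\nu\,(\nu+n-\nu-1)=n-1$. A subspace $\overline L$ fails to be transversal only if $\pi_\alpha(y)\in\overline L\subset\Pi$ for some such pair. For a given pair, this condition has codimension $c+r=n$ in the Grassmannian. The claim follows.

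The complement of $\prod_i\Af^{\alpha_i}$ in $Y$ is a simple normal crossings divisor. Each intersection of its components is again a product of projective spaces, mapped by multiplication onto a linear subspace of $\PP^n$, so the claim applies to it too. Hence $\pi_\alpha^{-1}(\overline L)$ is smooth, with simple normal crossings boundary. The Euler characteristic of its open part is the degree of the top Chern class of the logarithmic tangent bundle. If the $x_i$ are the hyperplane classes of the factors and $H=\sum_ix_i$, this gives
$$\chi_c(L,K_{\rho_\alpha})=\int_Y\Big(\frac H{1+H}\Big)^c\prod_i(1+x_i)^{\alpha_i}=\sum_{j=c}^n(-1)^{j-c}\binom{j-1}{c-1}\,j!\,[y^j]\prod_iA_{\alpha_i}(y),$$
where $A_a(y)=\sum_j\binom aj y^j/j!$. Now
\begin{equation}\label{eq:gf}
\sum_{a\geq0}A_a(y)u^a=\frac1{1-u}\exp\Big(\frac{yu}{1-u}\Big)=\exp\Big(\sum_{i\geq1}(1+iy)\frac{u^i}i\Big).
\end{equation}
So $A_a$ is the image of the $a$th complete symmetric function under the ring morphism that sends the $i$th power sum to $1+iy$. By the Frobenius character formula,
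$$\prod_iA_{\alpha_i}(y)=\sum_{\lambda\vdash n}\frac{\rho_\alpha(\lambda)}{z_\lambda}\prod_i(1+\lambda_iy).$$
This proves \eqref{eq:euler}.

Taking $\alpha=(n)$ in the last identity gives $\sum_\lambda j!\,e_j(\lambda)/z_\lambda=\binom nj$. Since $|\rho(\lambda)|\leq\dim\rho$, we obtain
$$|\chi_c(L,K_\rho)|\leq\dim\rho\,\sum_{j}\binom jc\binom nj=2^r\binom nr\dim\rho.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:betti}}

The next two lemmas are forms of Deligne's weak Lefschetz theorem \cite{Kat93} and of Katz's semicontinuity theorem \cite{Kat03}. They are combined in a similar way in \cite{WZ}. We include proofs, writing $K=K_\rho$.

\begin{lem}\label{lem:lef}
Let $L$ have dimension $h\geq1$, and let $L'$ be a general hyperplane of $L$. There is a map $H^{i-2}_c(L',K)\to H^i_c(L,K)$ that is surjective for $i>h$ and bijective for $i>h+1$.
\end{lem}

\begin{proof}
Identify $L$ with $\Af^h$. The map $(x,u)\mapsto(ux,u)$ is an affine open immersion of $L\times\Gm$ into $\Af^{h+1}$. So the extension by zero of $(K\boxtimes\Ql)[h+1]$ is perverse, and its Fourier transform is generically concentrated in degree $-h-1$. This means that, for a general affine function $w$ on $L$ and a nontrivial additive character $\psi$, the complex
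$$C=R\Gamma_c\big(L\times\Gm,\,K\otimes\mathcal L_\psi(uw(x))\big)$$
is concentrated in degree $h+1$. The same cohomology over $L\times\Af^1$ is $R\Gamma_c(L',K)[-2]$, where $L'=\{w=0\}$. Excision along $u=0$ gives the exact sequence
$$H^i(C)\to H^{i-2}_c(L',K)\to H^i_c(L,K)\to H^{i+1}(C).\qedhere$$
\end{proof}

\begin{lem}\label{lem:spec}
Among the affine subspaces $L$ of dimension $r$, the dimension of $H^r_c(L,K)$ is largest for general $L$.
\end{lem}

\begin{proof}
These subspaces form a smooth connected variety $S$, say of dimension $\sigma$. The incidence variety is smooth over $\Af^n$ and affine over $S$. Pull $K[\sigma+r]$ back to it, and let $N$ be the direct image with compact supports on $S$. By Artin's theorem $N\in{}^pD^{\geq0}$. Its lowest cohomology sheaf $\mathcal H=\mathcal H^{-\sigma}(N)$ has stalks $H^r_c(L,K)$.

If $i:Z\to S$ is the inclusion of a proper closed subset, then $i^!N$ lies in degrees $\geq-\dim Z>-\sigma$. So $\mathcal H$ has no sections supported on $Z$. It therefore embeds in $j_*j^*\mathcal H$, where $j$ is the inclusion of a dense open set on which $\mathcal H$ is lisse. As $S$ is normal, the stalks of $j_*j^*\mathcal H$ have dimension at most the generic rank.
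\end{proof}

To prove the theorem we may assume that $\rho$ is irreducible. If $\rho$ is trivial, then $K$ is constant and the statement is clear. Otherwise $R\Gamma_c(\Af^n,K)=0$, because $\Sn$ acts trivially on the cohomology of the space of roots. By descending induction on $r$, the bijectivity in Lemma \ref{lem:lef} shows that a general subspace of dimension $r$ has no cohomology in degrees above $r$. It has none in degrees below $r$ either. So Proposition \ref{prop:euler} bounds the dimension of its $H^r_c$ by $2^r\binom nr\dim\rho$. By Lemma \ref{lem:spec}, the same bound holds for every subspace of dimension $r$.

Finally, let $L$ be arbitrary of dimension $h$. Applying Lemma \ref{lem:lef} $h-r$ times shows that $H^{2h-r}_c(L,K)$ is a quotient of $H^r_c(L'',K)$ for some subspace $L''$ of dimension $r$. This proves Theorem \ref{thm:betti}.

\section{Sums of a factorization function over a class}\label{sec:main}

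\subsection{The estimate}

Consider on $\PP^1_k$ the divisor
$$\mm=\operatorname{div}_0(M)+(m+1)\infty=\sum_xm_x\,x,$$
of degree $n-h+1$. Let $\omega$ be the number of points in its support, and let $\omega_p$ be the number of those for which $p\mid m_x$. Put
$$s=\left\lfloor\min\left\{\frac np,\ \frac{h+(p-1)\omega}p,\ \frac{h+\omega_p}2\right\}\right\rfloor.$$

\begin{thm}\label{thm:main}
For every prime power $q$, every class $\mathcal I$ and every representation $\rho$ of $\Sn$,
$$\Bigg|\sum_{f\in\mathcal I}F_\rho(f)-\frac1{q^m\varphi(M)}\sum_{\substack{f\text{ monic},\ \deg f=n\\ \gcd(f,M)=1}}F_\rho(f)\Bigg|\leq2B(n,h)\,\dim\rho\ q^{\frac{h+s+1}2}.$$
\end{thm}

\begin{exmp}
For short intervals we have $M=1$ and $\omega=1$, so $s\leq\lceil h/p\rceil$. Since $B(n,h)\leq(2en/h)^h$, we obtain for $n\geq2$
$$\Big|\sum_{f\in\mathcal I}\mu(f)\Big|\leq2\Big(\frac{2en}h\Big)^hq^{\frac12\left(h+\lceil h/p\rceil+1\right)}.$$
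The power of $q$ is essentially that of \cite{Saw21}, and the factor $(n+2)^{2n-h}$ has become exponential.
\end{exmp}

The proof puts all the classes into one family and shows that its cohomology in degrees above $h+s+1$ is locally constant.

\subsection{Divided differences at the boundary}

View the polynomials of degree at most $n$ as sections of $\OO(n)$. Their restriction to $A=H^0(\mm,\OO(n)|_\mm)$ is surjective, with kernel of dimension $h$. Let $G\subset\PP(A)$ be the open set of lines spanned by nowhere vanishing sections. It is smooth and geometrically connected over $\FF_q$, of dimension $n-h$. For $a\in G$, the monic polynomials whose restriction lies in $a$ form an affine space $L_a$ of dimension $h$. The classes are the sets $L_a(\FF_q)$ with $a\in G(\FF_q)$.

Define the proper family
$$\tau:\Xb=\{(z,a)\in(\PP^1)^n\times G\ :\ f_z|_\mm\in a\}\longrightarrow G.$$
It contains the constant family $D\times G$, where $D=\{z:f_z|_\mm=0\}$. The complement $X$ has fibers $X_a=\pi^{-1}(L_a)$. The fiber $\Xb_a$ is the preimage under $\pi$ of the closure $\overline L_a\simeq\PP^h$, and $D$ is the preimage of its hyperplane at infinity.

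We now work over $k$. Call $\tau$ \emph{trivial} at a point if some \'etale neighborhood of that point is \'etale, over $G$, over a product $G\times F$. This is an open condition. Let $Z\subset\Xb$ be the closed set where it fails.

\begin{lem}\label{lem:triv}
Let $z^0$ be a closed point of the fiber $F=\Xb_a$, and let $\Gamma$ be a vector space. Let $\Theta$ be a morphism to $\Xb$ from a neighborhood of $(0,z^0)$ in $\Gamma\times F$, restricting to the inclusion on $0\times F$. If $\gamma\mapsto\tau\Theta(\gamma,z^0)$ has surjective differential at $0$, then $\tau$ is trivial at $z^0$.
\end{lem}

\begin{proof}
After replacing $\Gamma$ by a subspace, we may assume that the differential is bijective. Then $(\tau\Theta,\mathrm{pr}_2):\Gamma\times F\to G\times F$ is a morphism of smooth $F$-schemes that is \'etale at $(0,z^0)$. So $\tau\Theta$ is flat near this point. Its fiber over $a$ is \'etale over $F$ and contains the section $0\times F$, hence is locally equal to it. Thus $\Theta$ induces an isomorphism on the fibers over $a$, near $(0,z^0)$. By the fiberwise criterion of flatness \cite[11.3.10]{EGA}, $\Theta$ is \'etale at $(0,z^0)$.
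\end{proof}

Fix $a\in G(k)$ and $z^0\in D(k)$. Choose an affine coordinate $t$ on $\PP^1$ whose pole avoids $\mm$ and the $z_i^0$; a fixed set of $n+1$ coordinates suffices for all $z^0$. Then $A=\prod_xk[t]/(t-x)^{m_x}$, and we also write $a$ for a unit spanning the line $a$. Write
$$f=f_{z^0}=\prod_{x\in\mm}(t-x)^{n_x}\prod_{j=1}^\nu(t-y_j)^{\mu_j},$$
where $n_x\geq m_x$ and the $y_j$ are distinct and outside $\mm$. The element
$$\psi_x=(t-x)\Big(\frac{f'}f-\frac{a'}a\Big)\in k[t]/(t-x)^{m_x}$$
is well defined, and its value at $x$ is $n_x$. Let $e_x\in[0,m_x]$ be its order of vanishing, and put $E=\prod_x(t-x)^{e_x}$.

\begin{lem}\label{lem:bad}
If $\nu+1\geq\deg E$, then $\tau$ is trivial at $(z^0,a)$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the space of the following data: a scalar $\gamma_i$ for each $i$ with $z_i^0\notin\mm$, and a polynomial $w_x$ of degree less than $m_x$ for each $x\in\mm$. Put $\theta_x(t)=t+(t-x)w_x(t)$. For $z$ in $F=\Xb_a$ near $z^0$, set
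$$\tilde z_i=z_i+\gamma_i\ \text{ if }z_i^0\notin\mm,\qquad \tilde z_i=\theta_x(z_i)\ \text{ if }z_i^0=x\in\mm .$$
Then $f_{\tilde z}(\theta_x(t))=f_z(t)\,u_x(t)$, where
$$u_x(t)=\prod_{z_i^0=x}\frac{\theta_x(t)-\theta_x(z_i)}{t-z_i}\ \prod_{z_i^0\neq x}\frac{\theta_x(t)-\tilde z_i}{t-z_i}.$$
The factors of the first product are divided differences of $\theta_x$, hence polynomials. Let $R$ be the local ring of $\Gamma\times F$ at $(0,z^0)$. Every factor of $u_x$ is a unit of $R[t]/(t-x)^{m_x}$, and $t\mapsto\theta_x(t)$ is an automorphism of this ring. So we can define a unit $\tilde a\in R\otimes A$ by
$$\tilde a(\theta_x(t))\equiv a(t)\,u_x(t)\bmod(t-x)^{m_x}\qquad(x\in\mm).$$
On $F$ we have $f_z|_\mm=\lambda a$ for a regular function $\lambda$. It follows that $f_{\tilde z}|_\mm=\lambda\tilde a$. Hence $\Theta=(\tilde z,\tilde a)$ takes values in $\Xb$, and it is the inclusion at $0\in\Gamma$.

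Now fix $z=z^0$, and identify the tangent space of $G$ at $a$ with $A/k$ by dividing by $a$. The direction $\gamma_i$ is mapped to $-1/(t-z_i^0)$. In the direction $w_x$ we have $\tilde z=z^0$ and $u_x=f(\theta_x)/f$, while the other components of $a$ do not move. So this direction is mapped to $w_x\psi_x$ in the factor at $x$, and to $0$ in the other factors. The image of the differential is therefore spanned by the ideal $(E)$ and the fractions $1/(t-y_j)$. By Lemma \ref{lem:dd}(b) it is all of $A/k$, and Lemma \ref{lem:triv} applies.
\end{proof}

\begin{prop}\label{prop:dim}
For every $a\in G(k)$ we have $\dim Z_a\leq s$.
\end{prop}

\begin{proof}
The set $Z_a$ is closed in the projective variety $\Xb_a$, and $D$ is an ample divisor. So it suffices to prove that $\dim(Z_a\cap D)\leq s-1$, where the empty set has dimension $-1$.

In each of the finitely many charts, cut $D$ into finitely many locally closed pieces by fixing which coordinates are equal to each other or to points of $\mm$, and by fixing the $e_x$. By Lemma \ref{lem:bad}, only the pieces with $\deg E\geq\nu+2$ can meet $Z_a$. Consider such a piece.

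Let $\nu'$ be the number of $j$ with $p\nmid\mu_j$, and put $\nu''=\nu-\nu'$. If $e_x\geq1$, then $\psi_x(x)=0$, so $p\mid n_x$. Let $b$ be the number of $x$ with $e_x\geq1$ and $p\nmid m_x$; each of these has $n_x>m_x$. Since $n-\deg\mm=h-1$, we have
\begin{equation}\label{eq:count}
\nu'+p\nu''+b\leq h-1.
\end{equation}

Choose a divisor $E'=\prod_x(t-x)^{e'_x}$ of $E$ of degree $\nu'+1$, and let $\omega'$ be its number of distinct roots. Put
$$g=a^{-1}\prod_{p\nmid n_x}(t-x)^{n_x}\prod_{p\nmid\mu_j}(t-y_j)^{\mu_j}.$$
This is a unit modulo $E'$, and $(t-x)g'/g=\psi_x$ at each root $x$ of $E'$. So the expansion of $g$ modulo $(t-x)^{e'_x}$ involves only powers of $(t-x)^p$. Therefore $g$ lies in a fixed subspace of $k[t]/(E')$ of dimension $\sum_x\lceil e'_x/p\rceil$.

Consider the map that sends $(y_j)_{p\nmid\mu_j}$ to the line spanned by $g$ in $k[t]/(E')$. Its differential is $-\sum\mu_j\,dy_j/(t-y_j)$ modulo constants, which is injective by Lemma \ref{lem:dd}(b). So this map has finite fibers. On our piece, these $y_j$ thus range over a set whose dimension $\Delta$ satisfies
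$$\Delta\leq\sum_x\Big\lceil\frac{e'_x}p\Big\rceil-1,\qquad\Delta\leq\nu'.$$
The piece has dimension at most $\Delta+\nu''$, which we bound in three ways.

\begin{itemize}
\item At each root of $E'$ we have $e'_x\leq n_x$ and $p\mid n_x$. Hence $\Delta+\nu''\leq\frac1p(\sum_xn_x+p\nu'')-1\leq\frac np-1$.
\item From $\lceil e'_x/p\rceil\leq(e'_x+p-1)/p$ we get
\begin{equation}\label{eq:second}
p\Delta\leq\nu'+(p-1)(\omega'-1).
\end{equation}
With \eqref{eq:count} and $\omega'\leq\omega$, this gives $\Delta+\nu''\leq\frac{h+(p-1)\omega}p-1$.
\item Adding $(p-2)\Delta\leq(p-2)\nu'$ to \eqref{eq:second} gives $2\Delta\leq\nu'+\omega'-1$. With \eqref{eq:count} and $\omega'\leq\omega_p+b$, this gives $\Delta+\nu''\leq\frac{h+\omega_p}2-1$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $w=h+s+1$. Let $\mathcal R^i=(R^i(\tau|_X)_!\Ql\otimes\rho)^{\Sn}$. This is a sheaf on $G$, mixed of weights $\leq i$, with stalks $H^i_c(L_a,K_\rho)$.

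\begin{prop}\label{prop:lisse}
The sheaf $\mathcal R^i$ is lisse for $i>w$.
\end{prop}

\begin{proof}
It suffices to show that $R^i(\tau|_X)_!\Ql$ is lisse. This can be checked over $k$, after pulling back to the strict henselization of a smooth curve at a closed point. Let $a\in G(k)$ be the image of that point, and let $j:X\to\Xb$ be the inclusion.

The constant sheaf on $D\times G$ has no vanishing cycles, and the constant sheaf on $\Xb$ has none outside $Z_a$. So $R\Phi(j_!\Ql)$ is supported on $Z_a$. By Proposition \ref{prop:dim} and \S\ref{sub:tools}, its $b$th cohomology sheaf has support of dimension at most $\min(s,h-b)$. The cohomology of that sheaf vanishes in degrees above $2\min(s,h-b)$, which is at most $s+h-b$. Hence $H^i(\Xb_a,R\Phi j_!\Ql)=0$ for $i>h+s$, and the specialization map is bijective for $i>h+s+1$.
\end{proof}

For a power $Q$ of $q$ and $a\in G(\FF_Q)$, let $S_Q(a)$ be the sum of $F_\rho$ over $L_a(\FF_Q)$. By the trace formula, $S_Q$ is the trace function of $\sum_i(-1)^i\mathcal R^i$. From now on, implied constants are independent of $Q$ and $a$.

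\begin{lem}\label{lem:var}
The variance of $S_Q$ on $G(\FF_Q)$ is $O(Q^h)$.
\end{lem}

\begin{proof}
Identify $G(\FF_Q)$ with the group $(\FF_Q[T]/M)^\times\times(1+u\FF_Q[u])/u^{m+1}$, so that the class of a monic $f$ is $(f,\,u^{\deg f}f(1/u))$. For a nontrivial character $\chi$ of this group, the Riemann hypothesis \cite{Rhin} says that the sum of $\chi$ over the monic polynomials of degree $i$ is $O(Q^{i/2})$. By multiplicativity, $\sum_fF_{\rho_\alpha}(f)\chi(f)=O(Q^{n/2})$. By linearity the same holds for $F_\rho$. Parseval's identity then bounds the variance by $O(Q^n/|G(\FF_Q)|)=O(Q^h)$.
\end{proof}

In the Grothendieck group of lisse sheaves on $G$ over $\FF_q$, write
$$\sum_{i>w}(-1)^i[\mathcal R^i]=\sum_Vc_V[V],$$
where the $V$ are irreducible and pairwise non-isomorphic, and $c_V\neq0$. Each $V$ is pure of integer weight and geometrically semisimple. Its geometric invariants form a subsheaf, so either $V$ is geometrically constant or it has no geometric invariants.

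We claim that every $V$ of weight greater than $w$ is geometrically constant. Suppose not, and let $w'>w$ be the largest weight of a nonconstant $V$. Let $t_Q$ be $Q^{-w'/2}$ times the trace function of $\sum c_VV$, the sum being restricted to the nonconstant $V$ of weight $w'$. Then
$$S_Q(a)=C_Q+Q^{w'/2}\big(t_Q(a)+O(Q^{-1/2})\big),$$
with $C_Q$ independent of $a$. Since $w'>h$, Lemma \ref{lem:var} shows that the variance of $t_Q$ tends to $0$.

On the other hand, take $Q=q^j$. By the trace formula and Deligne's theorem, the mean of $t_Q$ is $o(1)$, and the mean of $|t_Q|^2$ is
$$\sum_{V,V'}c_Vc_{V'}\tr\big(\mathrm{Frob}_q^j\mid\mathrm{Hom}_{G_k}(V',V)\big)+o(1),$$
with the same restriction on $V$ and $V'$. Frobenius acts semisimply on these spaces, because $V\otimes V'^\vee$ is semisimple. Its eigenvalues have modulus $1$. By Schur's lemma, the eigenvalue $1$ occurs once if $V=V'$ and does not occur otherwise. So the Ces\`aro mean in $j$ of the variance of $t_Q$ is $\sum c_V^2>0$. This contradiction proves the claim.

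Now take $Q=q$. The geometrically constant $V$ contribute to $S_q(a)$ a number $C$ that does not depend on $a$. The other $V$, and the $\mathcal R^i$ with $i\leq w$, have weights at most $w$. Their total dimension at $a$, counted with multiplicities, is at most $\sum_i\dim H^i_c(L_a,K_\rho)$. Theorem \ref{thm:betti} therefore gives
$$|S_q(a)-C|\leq B(n,h)\dim\rho\ q^{w/2}\qquad\text{for all }a\in G(\FF_q).$$
The same bound holds for the average of $S_q$, and Theorem \ref{thm:main} follows from the triangle inequality.

\section{Primes in short intervals and progressions}\label{sec:primes}

The representations $\wedge^i\mathrm{std}$ in \eqref{eq:hooks} have total dimension $2^{n-1}$. The sum of $\Lambda$ over all monic polynomials of degree $n$ is $q^n$, and those not prime to $M$ contribute at most $d$. So Theorem \ref{thm:main} gives, for every class $\mathcal I$,
\begin{equation}\label{eq:lambda}
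\Big|\sum_{f\in\mathcal I}\Lambda(f)-\frac{q^{n-m}}{\varphi(M)}\Big|\leq6^nq^{\frac{h+s+1}2}+d.
\end{equation}
Let $\kappa$ be the number of distinct roots of $M$ whose multiplicity is divisible by $p$.

\begin{cor}\label{cor:primes}
Let $\eta>0$, and let $q>6^{4/\eta}$ be a prime power. There is $\delta>0$ such that every class with $h-\kappa\geq\eta n$ contains
$$\frac{q^{n-m}}{n\,\varphi(M)}\big(1+O(q^{-\delta n})\big)$$
irreducible polynomials. Both $\delta$ and the implied constant depend only on $q$ and $\eta$.
\end{cor}

\begin{proof}
The main term in \eqref{eq:lambda} is at least $q^h$. Since $s\leq(h+\kappa+1)/2$, the error is at most $q^{h+3/4}(6q^{-\eta/4})^n+d$. It remains to check that the class contains at most $q^{h/2+o(n)}$ proper powers. We count the $l$th powers for each prime $l\mid n$.

If $l=p$, two such powers differ by $g^p$, where $\deg g<(n-m)/p$ and $g$ is divisible by a fixed polynomial of degree at least $d/p$. This leaves at most $q^{\lceil h/p\rceil}$ possibilities.

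If $l\neq p$, the image of an $l$th root in the group $G(\FF_q)$ is determined up to $l$-torsion. This torsion has order at most $l^v$, where $v=O(n/\log n)$ is the number of distinct irreducible factors of $M$. Each element of $G(\FF_q)$ comes from at most $\max(1,q^{n/l-m-d})\leq q^{h/2}$ monic polynomials of degree $n/l$. So there are at most $\min(l^vq^{h/2},\,q^{n/l})$ such powers. The first bound suffices for $l\leq\log n$, and the second for $l>\log n$.
\end{proof}

We spell out three cases.

\medskip

\paragraph{\bf Short intervals.} Take $M=1$. In any characteristic, if $q>6^{4/\eta}$, the prime number theorem holds in every interval of length at least $q^{\eta n}$. Thus all but a proportion $\eta$ of the coefficients of an irreducible polynomial of large degree can be prescribed, starting from the top.

\medskip

\paragraph{\bf Arbitrary moduli.} Take $m=0$ and $q>6^{4/\eta}$. Since $\kappa\leq d/p$, the primes of degree $n$ are equidistributed modulo every $M$ with
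$$\deg M\leq(1-\eta)\frac p{p+1}\,n.$$
If no exponent in the factorization of $M$ is divisible by $p$, the range is $\deg M\leq(1-\eta)n$.

\medskip

\paragraph{\bf Large characteristic.} Suppose that $\frac1{2p}+\frac{\log6}{\log q}\leq\varepsilon$. This holds for every finite field of sufficiently large characteristic, prime fields included. Using $s\leq n/p$ in \eqref{eq:lambda}, we get for all $M$ of degree less than $n$ and all $f_0$ prime to $M$
$$\sum_{\substack{f\text{ monic},\ \deg f=n\\ f\equiv f_0\bmod M}}\Lambda(f)=\frac{q^n}{\varphi(M)}+O\Big(\big(q^{n-\deg M}\big)^{1/2}q^{\varepsilon n}\Big),$$
with an implied constant depending only on $q$. This is the error term of Montgomery's conjecture, except that the field has to be chosen after $\varepsilon$.

\begin{rem}\label{rem:open}
Two restrictions remain. First, $q$ must be large in terms of $\eta$. Second, Corollary \ref{cor:primes} says nothing when $\kappa\geq h$. This happens, for instance, when $M$ is the $p$th power of a squarefree polynomial and $\deg M\geq\frac p{p+1}n$. We do not know whether level $1-\varepsilon$ holds for such moduli when $p$ is small compared with $1/\varepsilon$.
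\end{rem}

\end{document}
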